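\documentclass{article}
\usepackage{amssymb,amsmath}
\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\newcommand{\punct}[1]{\smallskip\refstepcounter{punct}{\bf\thepunct. #1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\frg{\mathfrak g}\def\frh{\mathfrak h}\def\frq{\mathfrak q}
\def\fra{\mathfrak a}\def\frc{\mathfrak c}
\def\cI{\mathcal I}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\wt{\widetilde}\def\ov{\overline}
\def\phi{\varphi}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\begin{center}
\bf\Large Limit formula for orbital integrals\\
on semisimple symmetric spaces of arbitrary rank
\end{center}
\begin{center}
Claude\\
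Autonomous unpublished manuscript
\end{center}

{\small Let $G/H$ be a pseudo-Riemannian semisimple symmetric space. We express
the value of a function at the base point as a limit of explicit differential
operators applied to its integrals over regular $H$-orbits. This problem goes back
to Gelfand--Graev and Helgason. Solutions were known for groups, for the spaces
$G_\C/G_\R$, and in rank one. We also recover the integrals over singular semisimple
orbits, show that Harish-Chandra's formula keeps its one-chamber form when all root
multiplicities are even, and compare different real forms.}

\section{The limit formula}

\punct{Problem of orbital integrals.}
Consider a semisimple symmetric space $G/H$ with base point $o$. A function
$f\in C_c^\infty(G/H)$ can be integrated over generic orbits of $H$.
How can one find $f(o)$ from these integrals? If $H$ is compact, the orbits shrink
to $o$ and it suffices to pass to the limit. Otherwise they approach the nilpotent cone,
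the normalized integrals usually blow up, and $f(o)$ is hidden in lower terms
of the asymptotics. One asks for a {\it limit formula}: an expression of $f(o)$
as a limit of derivatives of orbital integrals.

For groups such a formula is the starting point of the classical approach to the Plancherel
theorem. Hirai's calculation \cite{Hir} for pseudounitary groups is based on it. So are
Neretin's formulas \cite{Ner} for the Gelfand--Gindikin projectors in
$L^2(\mathrm U(p,q))$, which are written in terms of the Vandermonde derivative of
orbital integrals. As is noted in \cite{Ner}, the separation of spectra is also a
question about pseudo-Riemannian symmetric spaces. For these spaces already the first
step of this approach has been missing.

\punct{Known results.}
a) For groups the limit formula is due to Gelfand and Naimark \cite{GN}, Gelfand and
Graev \cite{GGr}, and in general to Harish-Chandra \cite{HC1}, \cite{HC2}.

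b) Helgason \cite{Hel} solved the problem in 1959 for even-dimensional Lorentzian spaces of
constant curvature. Orloff \cite{Orl} treated semisimple spaces of rank one.
Grouy \cite{Gro} completed the indecomposable Lorentzian case; his paper also surveys
the problem.

c) The spaces $G_\C/G_\R$ have the same isotropy representations as groups.
For their orbital integrals and Plancherel formula, see Harinck \cite{Har}.

d) For the rank two pair
$(\mathfrak{gl}(4,\R),\mathfrak{gl}(2,\R)\times\mathfrak{gl}(2,\R))$,
Harinck and Jacquet \cite{HJ} described orbital integrals near
{\it nonzero} semisimple points.

We know of no limit formula for irreducible spaces of higher rank with noncompact $H$
beyond a) and c), for instance for $\mathrm{SL}(p+q,\R)/\mathrm{SO}(p,q)$.

\punct{Purpose of the paper.}
We give one formula for all semisimple symmetric spaces (Theorem \ref{th:main}).
It is easy to see that $f(o)$ is determined by the totality of orbital integrals,
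for example by Riesz potentials. Our formula is local: it involves finitely many
derivatives on finitely many rays.

The idea is to continue the asymptotic expansions of orbital integrals analytically
from all Cartan subspaces to the Riemannian dual space. There their signed sum
turns out to be the Taylor series of an average over a compact group.
Several ingredients have predecessors. Riemannian duality is the tool of
Flensted-Jensen \cite{FJ}. Functions of the invariant quadratic form are used in
\cite{GGr}, \cite{Hel}, \cite{Orl}, and Gaussians in \cite{Ver}. Deformations of
contours appear in Rossmann's limit formulas for Lie algebras \cite{Ros}, and
the monodromy of complex orbits in symmetric spaces was studied in \cite{Gri}, \cite{GVX}.

\punct{Symmetric spaces and Cartan subspaces.}\label{ss:notation}
Let $G$ be a connected semisimple Lie group with finite center, $\sigma$ an involution,
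$H$ an open subgroup of $G^\sigma$, and $\frg=\frh\oplus\frq$ the usual decomposition.
Let $B$ be the Killing form and $Q(Y)=B(Y,Y)$. A Cartan involution $\theta$ commuting with
$\sigma$ splits $\frq=\frq_+\oplus\frq_-$, where $\pm Q$ is positive on $\frq_\pm$. Put
$$
n=\dim\frq,\qquad n_-=\dim\frq_-,\qquad |Y|^2=Q(Y_+)-Q(Y_-).
$$
The Euclidean space $\frq^d=\frq_+\oplus i\frq_-$ is the tangent space of the
{\it Riemannian dual} of $G/H$. Its connected isotropy group $K^d$ is a compact form
of the connected linear group $H_\C$ with Lie algebra $\ad\frh_\C$.

Fix a maximal abelian subspace $\fra\subset\frq^d$, of dimension $r$. Let $W$ be its Weyl group and
$R_+$ the set of positive indivisible roots. Let $m_\alpha$ be the sum of the multiplicities
of $\alpha$ and $2\alpha$, so that $\sum m_\alpha=n-r$. Set
$$
k_\alpha=m_\alpha/2,\qquad \omega=\prod_{\alpha\in R_+}\alpha^{m_\alpha},\qquad
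D=\prod_{\alpha\in R_+}\alpha^2 .
$$
We use the following results of Kostant and Rallis \cite{KR}.

\smallskip
--- The algebra $\cI$ of $H$-invariant polynomials on $\frq_\C$ restricts isomorphically
onto $\C[\fra_\C]^W$. In particular, $D\in\cI$. We fix free homogeneous generators
$P_1,\dots,P_r$, real on $\frq$, of degrees $d_1,\dots,d_r$.

--- Each fiber of the map $(P_1,\dots,P_r)$ on $\frq_\C$ has pure dimension $n-r$ and consists
of finitely many $H_\C$-orbits. An orbit has dimension $n-r$ if and only if the $dP_j$ are
independent on it. This is the case wherever $D\ne0$.

\smallskip
A prime denotes the set of {\it regular} points, $D\ne0$. Let $\frc_1,\frc_2,\dots$ be
$\theta$-stable representatives of the finitely many $H$-classes of Cartan subspaces of $\frq$.
Let $M_j$ be the centralizer of $\frc_j$ in $H$ and $W_j=N_H(\frc_j)/M_j$.
Then $\frq'$ is the disjoint union of the open sets $H\frc_j'$, and
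$H/M_j\times\frc_j'\to H\frc_j'$ is a covering of degree $\#W_j$, see \cite{OM}.
We often omit the index $j$. Components of $\frc'$ are called {\it chambers}.

The space $(\frc\cap\frq_+)\oplus i(\frc\cap\frq_-)$ is maximal abelian in $\frq^d$.
We identify it with $\fra$ by an element of $K^d$. Then
$$
\fra=\fra_+\oplus\fra_-,\qquad \frc=\fra_+\oplus i\fra_-\subset\fra_\C,\qquad r_\pm:=\dim\fra_\pm,
$$
where the orthogonal decomposition of $\fra$ depends on $\frc$.
For $Z=Z_++Z_-\in\fra'$ consider the arc
\begin{equation}
Z(\phi)=Z_++e^{-i\phi}Z_-,\qquad 0\le\phi\le\pi/2 .
\label{eq:arc}
\end{equation}
It lies in $\fra_\C'$, since the numbers $\alpha(Z_\pm)$ are real and have nonzero sum.
It joins $Z$ with the point $Z^\frc:=Z_+-iZ_-\in\frc'$.
With $\sgn z=z/|z|$, define
\begin{equation}
\varepsilon_\frc(Z)=i^{\,r_--n_-}\,\frac{\sgn\omega(Z)}{\sgn\omega(Z^\frc)}.
\label{eq:eps}
\end{equation}
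The polynomials $D$ and $\omega^2$ are real on $\frc$. So $\sgn\omega$ is constant on each chamber, and
$\varepsilon_\frc$ is a fourth root of unity depending only on the Weyl chamber of $Z$.

\punct{Orbital integrals.}
All Lebesgue measures are those determined by $B$. The volume of $K^dZ$, $Z\in\fra'$,
is $\gamma|\omega(Z)|$ with a constant $\gamma$. Similarly, for $X\in\frc'$ the
pseudo-Riemannian volume element of the orbit $HX$ is $\gamma|\omega(X)|\,dh$, where $dh$ is an invariant
measure on $H/M$ independent of $X$. This normalizes $dh$.
For $f\in C_c^\infty(G/H)$ and small $X\in\frc'$ put
$$
\Phi^\frc_f(X)=\int_{H/M}f(h\exp X\cdot o)\,dh .
$$

\punct{Rotation operators.}
For $\xi\in\fra_\C$ consider the Dunkl operators \cite{Dun1}
$$
T_\xi=\partial_\xi+\sum_{\alpha\in R_+}k_\alpha\frac{\alpha(\xi)}{\alpha(x)}(1-s_\alpha),
$$
where $s_\alpha$ are the reflections. They commute, so $p(T)$ is defined for $p$ in the symmetric algebra
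$S(\fra_\C)$, which we identify with $\C[\fra_\C]$ by $B$. Move all elements of $W$ in $p(T)$ to the right
and replace them by 1. The result is a differential operator $p^\flat$ on $\fra_\C'$ with rational
coefficients. It acts also on smooth functions on $\frc'$.

Given $Z\in\fra'$, solve the linear equation
\begin{equation}
\frac{dp}{d\phi}=-\dot Z(\phi)\,p+\sum_{\alpha\in R_+}k_\alpha
\frac{\alpha(\dot Z(\phi))}{\alpha(Z(\phi))}\,(p-s_\alpha p),\qquad p(0)=1,
\label{eq:ode}
\end{equation}
in the finite-dimensional algebra $S(\fra_\C)$ modulo terms of degree $>n-r$.
Let $p_Z=p(\pi/2)$, regarded as a polynomial of degree $\le n-r$. For a smooth function
$\Phi$ on $\frc'$ set
$$
(\nabla_\frc\Phi)(Z):=(p_Z^\flat\Phi)(Z^\frc).
$$
Thus $\nabla_\frc$ is a differential operator of order $\le n-r$, followed by the
linear substitution $Z\mapsto Z^\frc$. It commutes with dilations. It depends only on the roots, their
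multiplicities, and the decomposition $\fra=\fra_+\oplus\fra_-$.

\punct{Formula for $f(o)$.}

\begin{theorem}\label{th:main}
For any semisimple symmetric space $G/H$, any $f\in C_c^\infty(G/H)$, and any $Z\in\fra'$,
\begin{equation}
f(o)=\lim_{t\to+0}\ \sum_j\frac1{\#W_j}\sum_{w\in W}
\varepsilon_{\frc_j}(wZ)\,\bigl(\nabla_{\frc_j}\Phi_f^{\frc_j}\bigr)(t\,wZ).
\label{eq:main}
\end{equation}
The error is $O(t^N)$ for every $N<1/2$.
\end{theorem}

{\sc Remark.} If $\frq=\frq_+$, then $\varepsilon=1$, $\nabla=1$, and we get the obvious
formula. In general the separate summands can diverge.

\smallskip
{\sc Example.} The one-sheeted hyperboloid has two Cartan subspaces $\frq_\pm$, and $k=1/2$.
On $\frq_+$ we have $\varepsilon=-i$, $\nabla=1$. On $\frq_-$ we have $\varepsilon=i$, and
(\ref{eq:ode}) gives $p=1+i\phi Z(\phi)$. Hence
$$
f(o)=\lim_{t\to+0}\ i\sum_\pm\Bigl[\Bigl(1+\frac{\pi i}2\,t\frac d{dt}\Bigr)\Phi_f^{\frq_-}(\pm t)
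-\Phi_f^{\frq_+}(\pm t)\Bigr].
$$
This agrees with the elementary asymptotics $\Phi_f(\pm t)=-\pi^{-1}f(o)\log t+O(1)$.

\punct{Further structure of the paper.}
In Section 2 we construct asymptotic expansions of orbital integrals. In Section 3 we prove an
identity for all their terms (Theorem \ref{th:germs}) and deduce Theorem \ref{th:main}.
Section 4 deals with even multiplicities, singular orbits, and different real forms.

\section{Asymptotic expansions. Preliminaries}

\punct{Passage to the tangent space.}\label{ss:tangent}
Put $s(gH)=\Ad(g\sigma(g)^{-1})$, so that $s(\exp Y\cdot o)=e^{2\ad Y}$.
Let $\chi$ be a smooth function of $P_1,\dots,P_r$ that equals 1 when all $P_j$ are small. Take its support
so small that the eigenvalues of $\ad Y$ have modulus $\le1$ on it.
On this set $2\ad Y$ is the principal logarithm of $s(\exp Y\cdot o)$. So $Y$ is bounded if
$\exp Y\cdot o$ stays in a compact set, and $\chi(Y)f(\exp Y\cdot o)$ has compact support.
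Therefore it suffices to prove (\ref{eq:main}) for
$$
f\in C_c^\infty(\frq),\qquad \Phi_f(X)=\int_{H/M}f(hX)\,dh,
$$
and we use this setting in the proofs. The map $H/M\times\frc'\to\frq'$ is proper, so
$\Phi_f$ is smooth on $\frc'$. Its support is bounded. Orbits are orthogonal to $\frc$, which gives
the Weyl integration formula
\begin{equation}
\int_\frq f\,dY=\gamma\sum_j\frac1{\#W_j}\int_{\frc_j}\Phi_f^{\frc_j}\,|\omega|\,dX .
\label{eq:weyl}
\end{equation}

\punct{Radial parts.}
Let $E$ be the Euler field and $\zeta_j$ the $B$-gradient of $P_j$. These fields are $H$-invariant and
tangent to $\frc$. For $P\in\cI$ let $\partial(P)$ be the corresponding operator with constant
coefficients, and put $\square=\partial(Q)$. We have $\Phi_{\xi f}=0$ for the vector fields $\xi$ coming from $\frh$, and
\begin{equation}
\Phi_{Pf}=P\Phi_f,\quad \Phi_{Ef}=E\Phi_f,\quad \Phi_{\zeta_jf}=\zeta_j\Phi_f,\quad
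\Phi_{\partial(P)f}=P^\flat\Phi_f .
\label{eq:radial}
\end{equation}
Only the last relation needs comment. In the coordinates $H/M\times\frc'$ the operator
$\square$ is the sum of the Laplacian of the orbit, which integrates to zero, and of
$$
Q^\flat=\square_\frc+\sum m_\alpha\,\alpha^{-1}\partial_\alpha .
$$
This is the case $P=Q$. For $P$ homogeneous of degree $d$ use the identities
$2^dd!\,\partial(P)=(\ad\square)^dP$ and $2^dd!\,P^\flat=(\ad Q^\flat)^dP$, see \cite{Hec}.
The same argument shows that $\partial(P)$ acts on $\cI\simeq\C[\fra_\C]^W$ as $P^\flat$.

Choose a common multiple $d_*$ of the $d_j$ and put $P_*=\sum P_j^{2d_*/d_j}$. This polynomial is positive on
$\frc\setminus0$, so $P_*^\flat$ is elliptic on $\frc'$.

\punct{Admissible functions.}
A holomorphic germ $u$ at a point of $\fra_\C'$ is {\it admissible} if $P^\flat u=0$
for all homogeneous $P\in\cI$ of sufficiently large degree. It {\it has degree $a$} if it is
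killed by a power of $E-a$; thus logarithms are allowed. We use the same terms
for real-analytic functions on $\frc'$.

\begin{lemma}\label{l:adm}
Let $u$ be admissible.

{\rm a)} It continues analytically along every path in $\fra_\C'$.

{\rm b)} Let $S$ be a bounded real semialgebraic set and $x:S\to\fra_\C'$ a polynomial map. Let a branch
of $u$ be chosen continuously over $S$. Then $|u(x)|\le C|D(x)|^{-A}$ on $S$ for some $C$, $A$.

{\rm c)} If $u\ne0$ has degree $a\in\C$, then $a\in\frac12\Z$ and $a\ge r-n$. Moreover, $p^\flat u=0$ for all
homogeneous $p\in S(\fra_\C)$ of degree $>a+n-r$.

{\rm d)} For $u$ defined on $\frc'$, let $\wt u(Z)$ be its continuation from $Z^\frc$ to $Z\in\fra'$
along the arc {\rm(\ref{eq:arc})}. If $u$ has degree $a\le0$, then $\wt u=\nabla_\frc u$.
\end{lemma}

{\sc Proof.} a) We use the usual passage to a Knizhnik--Zamolodchikov system, cf.\ \cite{Opd2}.
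The definition of $T_\xi$ gives
\begin{equation}
\partial_\xi\, p^\flat u=(\xi p)^\flat u-\sum_\alpha k_\alpha\frac{\alpha(\xi)}{\alpha(x)}\,(p-s_\alpha p)^\flat u .
\label{eq:KZ}
\end{equation}
We have $(pP)^\flat=p^\flat P^\flat$ for $P\in\cI$, and $S(\fra_\C)$ is a finite $\cI$-module. Hence
$p^\flat u=0$ for all homogeneous $p$ of large degree. So (\ref{eq:KZ}) is a finite linear Pfaffian system
for the vector $U=(p^\flat u)_p$. Its coefficients are holomorphic on $\fra_\C'$, and a) follows.

b) Fix $e$ in the open positive Weyl chamber. Cut $S$ into finitely many connected semialgebraic pieces
so that on each of them, for some root of unity $z$, the arguments of all $\alpha(x)/z$ stay away from $\pi$.
On such a piece
$$
|\alpha(x+\tau ze)|\ge c\,(|\alpha(x)|+\tau),\qquad 0\le\tau\le1,\quad\alpha\in R_+ .
$$
A bounded connected semialgebraic set has finite inner diameter, and the coefficients of (\ref{eq:KZ})
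are bounded at the points $x+ze$. Hence $U(x+ze)$ is bounded. Gronwall's inequality in $\tau$ now
bounds $|U(x)|$ by a constant times a power of $\prod(1+|\alpha(x)|^{-1})$.

c) The central element $\rho=\sum k_\alpha(1-s_\alpha)$ of $\C[W]$ is diagonalizable, with eigenvalues in
$[0,n-r]$. They lie in $\frac12\Z$, since the sum of a conjugacy class of involutions has integer eigenvalues.
Let $l$ be the largest degree of a homogeneous $p$ with $p^\flat u\ne0$. We can assume that
$\rho p=\mu p$. By (\ref{eq:KZ}), $Ep^\flat u=-\mu\,p^\flat u$. Hence $a-l=-\mu$, which implies c).

d) Let $p(\phi)$ be the solution of (\ref{eq:ode}). By c), terms of degree $>n-r$ annihilate $u$.
So (\ref{eq:KZ}) shows that $(p(\phi)^\flat u)(Z(\phi))$ has zero derivative in $\phi$.
Compare $\phi=0$ and $\phi=\pi/2$. \hfill$\square$

\punct{The expansion.}
Denote by $\cE$ the space $L^1_{\rm loc}(\frc\setminus0,\,|\omega|\,dX)$. Note that its seminorms control a function
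up to the walls.

\begin{lemma}\label{l:exp}
For $f\in C_c^\infty(\frq)$ there are unique admissible functions $\Gamma_a=\Gamma_a^\frc(f)$ on $\frc'$,
of degrees $a\in\frac12\Z$, $a\ge r-n$, with the following property. For any real $N\notin\frac12\Z$ the remainder
$$
R_N=R_N(f):=\Phi_f-\sum_{a<N}\Gamma_a
$$
satisfies $R_N(t\,\cdot)=O(t^N)$ as $t\to+0$, both in $\cE$ and in $C^\infty(\frc')$.
The formal series $\Gamma(f)=\sum\Gamma_a(f)$ satisfies {\rm(\ref{eq:radial})}. The maps
$f\mapsto\Gamma_a(f)\in\cE$ are continuous in the Schwartz topology.
\end{lemma}

{\sc Proof.} We apply the standard $b$-function argument. Fix $\mu\in\mathbb N$. Let $\mathcal A$ be the algebra of
differential operators on $\frq_\C$ with polynomial coefficients. Let $\mathcal J$ be the right ideal generated by
the vector fields from $\frh$ and by the homogeneous invariants of degree $\ge\mu$.
The characteristic variety of $\mathcal A/\mathcal J$ lies in the union of the conormal bundles of the
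$H_\C$-orbits in the cone $P_1=\dots=P_r=0$. These orbits are finite in number, so the module is holonomic.
Hence its endomorphism algebra is finite-dimensional (see, e.g., \cite{Bjo}). Left multiplication by $E$ preserves
$\mathcal J$ and defines an endomorphism. Therefore $b(E)\in\mathcal J$ for some polynomial $b\ne0$, and
$$
b(E)\,\Phi_f=\sum_\nu F_\nu\,\Phi_{A_\nu f},
$$
where $A_\nu\in\mathcal A$ and the $F_\nu\in\cI$ are homogeneous of degree $\ge\mu$.

By (\ref{eq:weyl}), $\Phi_g(t\,\cdot)=O(t^{-n}\|g\|_{L^1})$ in $\cE$ for every $g$. So the smooth $\cE$-valued function
$v(t)=\Phi_f(t\,\cdot)$ satisfies
$$
v(t)=O(t^{-n}),\qquad b(t\,d/dt)\,v(t)=O(t^{\mu-n}).
$$
Factor $b$ and solve the resulting first order equations. We find that $v(t)$ is a finite sum
$\sum t^a(\log t)^l\,v_{a,l}$ plus $O(t^{\mu-n-1})$, with coefficients bounded by Schwartz seminorms of $f$.
Since $\mu$ is arbitrary, $v$ has a complete asymptotic expansion. Such an expansion is unique, and all its exponents
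satisfy $\mathrm{Re}\,a\ge-n$.

Put $\Gamma_a=v_{a,0}$. Uniqueness, applied to dilations, gives
$\sum_lt^a(\log t)^lv_{a,l}=\Gamma_a(t\,\cdot)$. So $\Gamma_a$ is killed by a power of $E-a$.
Uniqueness also gives the relations (\ref{eq:radial}) termwise, in the sense of distributions on $\frc'$. In particular,
$$
P^\flat\Gamma_a(f)=\Gamma_{a-\deg P}(\partial(P)f)=0\qquad\text{if $\deg P>\mathrm{Re}\,a+n$.}
$$
Taking for $P$ a power of $P_*$, we see that $\Gamma_a$ is real-analytic. So it is admissible, and
Lemma \ref{l:adm}.c restricts the exponents as claimed.

Finally, every power of $P_*^\flat$ applied to $R_N(t\,\cdot)$ is $O(t^N)$ in $\cE$, by the expansions
for the functions $\partial(P_*)^mf$. Interior elliptic estimates give the bound in $C^\infty(\frc')$.
\hfill$\square$

\section{Evaluation of the limit}

\punct{The identity for all terms of the expansion.}
Let $f_a$ be the homogeneous term of degree $a$ in the Taylor series of $f$ at 0.
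It is a polynomial on $\frq_\C$. We put $f_a=0$ if $a$ is not a nonnegative integer.

\begin{theorem}\label{th:germs}
For any $f\in C_c^\infty(\frq)$, $a\in\frac12\Z$, and $Z\in\fra'$,
\begin{equation}
\sum_j\frac1{\#W_j}\sum_{w\in W}\varepsilon_{\frc_j}(wZ)\,\wt\Gamma_a^{\frc_j}(wZ)=\int_{K^d}f_a(kZ)\,dk,
\label{eq:germs}
\end{equation}
where $dk$ is the probability Haar measure.
\end{theorem}

To prove this, we find the asymptotics of $\int_\frq fPe^{-i\lambda Q}\,dY$, $P\in\cI$, as $\lambda\to+\infty$
in two ways. We write
$$
\varkappa=e^{-\pi i/4}\lambda^{-1/2}.
$$

\punct{Contribution of the remainder.}

\begin{lemma}\label{l:rem}
Let $N>0$, $N\notin\frac12\Z$, and let $P\in\cI$ be homogeneous of degree $d$. Then, uniformly in $\delta>0$,
$$
\int_\frc R_N\,P\,|\omega|\,e^{-i\lambda Q-\delta|X|^2}dX=O\bigl(\lambda^{-(N+n+d)/2}\bigr).
$$
\end{lemma}

{\sc Proof.} The integrand is singular on the walls, so we integrate by parts along a field tangent to them:
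$$
\eta=\frac1{P_*}\sum_j\frac{P_j^{2d_*/d_j-1}}{2d_j}\,\zeta_j .
$$
It is smooth on $\frc\setminus0$, and $\eta Q=1$ because $\zeta_jQ=2d_jP_j$.
The polynomial fields $\zeta_j$ on $\fra_\C$ are $W$-invariant, so $\zeta_j\alpha$ is divisible by $\alpha$. Hence
$(\eta D)/D$ and $(\eta|\omega|)/|\omega|$ are smooth on $\frc\setminus0$.

Let $\eta^*$ be the formal transpose of $\eta$. Suppose that $\psi\in C^\infty(\frc')$ vanishes outside a compact subset of
$\frc\setminus0$, and that $\psi$, $\eta^*\psi$ are integrable. Then integration by parts against a smooth function produces no
boundary terms. Indeed, insert a factor $\beta(mD)$, where $\beta$ is smooth, vanishes near 0, and equals 1 outside $[-1,1]$.
Its $\eta$-derivative is bounded uniformly in $m$ and tends to zero on $\frc'$ as $m\to\infty$.

Let $\zeta$ be any product of the operators $\zeta_j$. It raises degrees by some integer $e$, and
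$\zeta R_N(f)=R_{N+e}(\zeta f)$. Therefore
\begin{equation}
\zeta\,[R_N(\tau\,\cdot)]=O(\tau^N)\quad\text{in $\cE$, for all $\tau>0$.}
\label{eq:conormal}
\end{equation}
For $\tau\le1$ this is Lemma \ref{l:exp}. For $\tau\ge1$ it holds because $\Phi_{\zeta f}$ has bounded support and
the subtracted terms have degrees $<N+e$.

Take a dyadic partition of unity $1=\sum_{\tau\in2^\Z}\chi_0(X/\tau)$ with $\chi_0\in C_c^\infty(\frc\setminus0)$.
The term of our integral with index $\tau$ is $\tau^{n+d}\int\psi_\tau e^{-i\lambda\tau^2Q}dX$, where
$$
\psi_\tau(X)=\chi_0(X)\,e^{-\delta\tau^2|X|^2}R_N(\tau X)\,P(X)\,|\omega(X)|.
$$
By (\ref{eq:conormal}), $\|(\eta^*)^m\psi_\tau\|_{L^1}\le C_m\tau^N$ uniformly in $\delta$. So this term is
$$
O\bigl(\tau^{N+n+d}\min\{1,(\lambda\tau^2)^{-m}\}\bigr).
$$
It remains to take $2m>N+n+d$ and sum over $\tau$. \hfill$\square$

\punct{Rotation of the contour.}

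\begin{lemma}\label{l:rot}
Let $\Gamma$ be an admissible function of degree $a$ on $\frc'$. For all large integers $A$, the function $D^A\wt\Gamma$ is
bounded on $\fra'$ by a polynomial, and for every homogeneous $P\in D^A\cI$ of degree $d$,
\begin{multline*}
\lim_{\delta\to+0}\int_\frc\Gamma\,P\,|\omega|\,e^{-i\lambda Q-\delta|X|^2}dX=\\
=i^{n_-}\varkappa^{n+d+a}\sum_{l\ge0}\frac{(\log\varkappa)^l}{l!}
\int_\fra\varepsilon_\frc\cdot\bigl((E-a)^l\wt\Gamma\bigr)\,P\,|\omega|\,e^{-Q}dZ .
\end{multline*}
The sum is finite.
\end{lemma}

{\sc Proof.} Let $\Lambda$ be the set of pairs $y=(y_1,y_2)$ of nonzero complex numbers whose arguments lie in
$(-\pi/4,\pi/4)$. For $X=X_++X_-\in\frc'$ put $X_y=y_1X_++y_2X_-$.
The number $\alpha(X_+)$ is real, $\alpha(X_-)$ is imaginary, and $\mathrm{Re}(y_2/y_1)>0$. So $X_y$ is regular.
On each chamber $|\omega|$ is a constant multiple of $\omega$. Hence for $\psi=\Gamma P|\omega|$ the function
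$y\mapsto\psi(X_y)$ continues holomorphically from $y=(1,1)$ to the convex set $\Lambda$.

For $t>0$ we have
\begin{equation}
\Gamma(tx)=t^a\sum_l\frac{(\log t)^l}{l!}\,\bigl((E-a)^l\Gamma\bigr)(x),
\label{eq:dil}
\end{equation}
and the functions $(E-a)^l\Gamma$ are admissible. Apply Lemma \ref{l:adm}.b to them, with the set of
$(X,y)\in\frc'\times\Lambda$ such that $|X|\le1$, $|y|\le1$. Together with (\ref{eq:dil}), this shows that for large $A$ the
functions $D^A(E-a)^l\Gamma$, evaluated at $X_y$, are bounded by a polynomial in $|X|$. The bound is uniform on bounded subsets of $\Lambda$.
The same is then true for $\psi(X_y)$.

Consequently both sides of
\begin{equation}
\int_\frc\psi(X)\,e^{-|X_+|^2/y_1^2-|X_-|^2/y_2^2}\,dX=y_1^{r_+}y_2^{r_-}\int_\frc\psi(X_y)\,e^{-|X|^2}dX
\label{eq:scale}
\end{equation}
are holomorphic on $\Lambda$. For positive $y_1$, $y_2$ the equality is a change of variables, so it holds on all of $\Lambda$.

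Take $y_1=(\delta+i\lambda)^{-1/2}$, $y_2=(\delta-i\lambda)^{-1/2}$. The left side becomes the integral in the lemma.
As $\delta\to+0$, we have $y\to(\varkappa,i\varkappa)$ and $X_y\to\varkappa Z$, where $Z=X_++iX_-\in\fra$.
Here $X=Z^\frc$, $|X|^2=Q(Z)$, and $dX=dZ$. For almost all $X$ the point $Z$ is regular. The ratio $y_2/y_1$
comes from 1 to $i$ through the right half-plane, as it does on the arc (\ref{eq:arc}). Therefore
$$
\psi(X_y)\to\varkappa^{d+n-r}\,\wt\Gamma(\varkappa Z)\,P(Z)\,\frac{\omega(Z)}{\sgn\omega(Z^\frc)},
$$
where $\wt\Gamma(\varkappa Z)$ is given by (\ref{eq:dil}) with $t=\varkappa$. The polynomial bounds pass to the limit, and
(\ref{eq:dil}) with $t=\varkappa^{-1}$ gives the bound for $D^A\wt\Gamma$. It remains to apply dominated convergence in (\ref{eq:scale}) and to note that
$$
i^{r_-}\omega(Z)/\sgn\omega(Z^\frc)=i^{n_-}\varepsilon_\frc(Z)\,|\omega(Z)|.\qquad\square
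$$

\punct{Proof of Theorem \ref{th:germs}.}
Fix $N>0$, $N\notin\frac12\Z$. Choose $A$ so that Lemma \ref{l:rot} applies to all $\Gamma_a^{\frc_j}$ with $a<N$.
Let $P\in D^A\cI$ be homogeneous of degree $d$.

The stationary phase formula for a quadratic form (\cite{Hor}, Section 7.7) says that for $g\in C_c^\infty(\frq)$
$$
\int_\frq g\,e^{-i\lambda Q}dY\sim i^{n_-}\varkappa^n\pi^{n/2}\bigl(e^{\varkappa^2\square/4}g\bigr)(0).
$$
For a polynomial $F$ we have $\pi^{n/2}(e^{\square/4}F)(0)=\int_{\frq^d}Fe^{-Q}dY$. Hence
\begin{equation}
\int_\frq fPe^{-i\lambda Q}dY=i^{n_-}\sum_{a<N}\varkappa^{n+d+a}\int_{\frq^d}f_aP\,e^{-Q}dY+O(|\varkappa|^{n+d+N}).
\label{eq:stat}
\end{equation}

On the other hand, transform the left side by (\ref{eq:weyl}). On each $\frc_j$ insert the factor $e^{-\delta|X|^2}$, write
$\Phi_f=\sum_{a<N}\Gamma_a+R_N$, and let $\delta\to+0$. Lemmas \ref{l:rem} and \ref{l:rot} give a second expansion
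with the same error as in (\ref{eq:stat}). Comparing the coefficients of $\varkappa^{n+d+a}(\log\varkappa)^0$, we get for $a<N$
$$
\gamma\sum_j\frac1{\#W_j}\int_\fra\varepsilon_{\frc_j}\wt\Gamma_a^{\frc_j}\,P\,|\omega|\,e^{-Q}dZ=\int_{\frq^d}f_aP\,e^{-Q}dY.
$$
Average the integrand on the left over $W$, and apply the Weyl integration formula for $\frq^d$ on the right.
If $V$ denotes the difference of the two sides of (\ref{eq:germs}), we obtain
$$
\int_\fra V\,D^A\,|\omega|\,F\,e^{-Q}dZ=0
$$
for all $W$-invariant polynomials $F$. The function $VD^A|\omega|$ is $W$-invariant, so the equality holds for all polynomials $F$.
This function is bounded by a polynomial, and polynomials are dense in $L^2(\fra,e^{-Q}dZ)$. Thus $V=0$ almost
everywhere, and by continuity everywhere on $\fra'$. Since $N$ is arbitrary, the theorem follows. \hfill$\square$

\punct{Proof of Theorem \ref{th:main}.}
Let $0<N<1/2$. The operator $\nabla_\frc$ commutes with dilations. So Lemmas \ref{l:exp} and \ref{l:adm}.d give
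$$
(\nabla_\frc\Phi_f)(tZ)=\sum_{a\le0}\wt\Gamma_a(tZ)+O(t^N).
$$
Substitute this into (\ref{eq:main}) and apply (\ref{eq:germs}) at the point $tZ$. The terms with $a<0$ cancel, and the terms with
$a=0$ add up to $f(0)$. \hfill$\square$

\section{Refinements of the limit formula}

\punct{Even multiplicities.}
In this subsection all $k_\alpha$ are integers. Besides groups and $G_\C/G_\R$, this covers all real forms of
$\mathrm{SL}_{2m}/\mathrm{Sp}_{2m}$ and $E_6/F_4$. Here one algebraic operator and one chamber are enough.

We recall Opdam's shift operators \cite{Opd1} in Heckman's form \cite{Hec}. For $l=1,\dots,\max k_\alpha$ put
$\pi_l=\prod_{k_\alpha\ge l}\alpha$. Let $T^{(l)}$ be the Dunkl operators with parameters $\min(k_\alpha,l)$.
On $W$-invariant functions $\pi_l(T^{(l-1)})\circ\pi_l$ acts as a $W$-invariant differential operator $\cD_l$ of degree 0.
For $P\in\cI$, it intertwines the operators $P^\flat$ built from $T^{(l)}$ and from $T^{(l-1)}$. The constant $\cD_l1$ is positive, by positivity of Dunkl's
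inner product \cite{Dun2}. Thus a multiple $\cD$ of $\cD_1\cD_2\cdots$ satisfies
$$
\cD\,P^\flat=\partial(P|_\fra)\,\cD,\qquad\cD1=1 .
$$
For groups $\cD$ is proportional to $\partial(\pi_1)\circ\pi_1$, the Lie algebra version of the Vandermonde operator in
\cite{Hir}, \cite{Ner}.

For a chamber $C\subset\frc_j'$ define the weight
$$
e_C=\frac1{\#W_j}\sum_{w\in W:\ (wZ)^{\frc_j}\in C}\varepsilon_{\frc_j}(wZ).
$$
It does not depend on $Z\in\fra'$.

\begin{theorem}\label{th:even}
Let all $m_\alpha$ be even. For each chamber $C$ there is a constant $c_C$ such that
$$
\lim_{t\to+0}(\cD\Phi_f)(tX)=c_C\,f(o)\qquad\text{for all $f\in C_c^\infty(G/H)$, $X\in C$.}
$$
Moreover, $\sum_Ce_Cc_C=1$, where the sum is over the chambers of all $\frc_j$. In particular, some $c_C$ is nonzero.
\end{theorem}

\begin{lemma}\label{l:rat}
If all $k_\alpha$ are integers, then admissible functions are rational, and $W$-invariant ones are polynomials.
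\end{lemma}

{\sc Proof} (cf.\ \cite{Opd2}). Restrict (\ref{eq:KZ}) to the normal line at a generic point of a wall, with coordinate
$y=\alpha(x)$. We get $U'=\Omega(y)U$, where $\Omega$ has a simple pole with residue $-k_\alpha(1-s_\alpha)$ and
$\Omega(-y)=-s_\alpha\Omega(y)s_\alpha$. Let $U_\pm$ be the components of $U$ in the eigenspaces of $s_\alpha$.
In the variable $y^2$ the vector $(U_+,U_-/y)$ satisfies a system with a simple pole. Its residue is block triangular, with
scalar diagonal blocks $0$ and $-k_\alpha-\frac12$. This residue is diagonalizable and nonresonant, so the monodromy has square 1.
Hence the monodromy in $y$ is trivial. Loops around generic points of walls generate $\pi_1(\fra_\C')$. So $u$ is single-valued, and by
Lemma \ref{l:adm}.b some $D^Au$ is entire. The operator $E$ preserves the finite-dimensional space of functions killed by all $P^\flat$ of degree
above a given bound. So $D^Au$ is $E$-finite, and therefore it is a polynomial.

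Let $u$ be $W$-invariant and have a pole on a wall, with leading term $\alpha^eu_0$. Then $e<0$ is even.
The leading term of $Q^\flat u$ is $B(\alpha,\alpha)\,e(e-1+m_\alpha)\,\alpha^{e-2}u_0\ne0$. Iterating, we see that no power of
$Q^\flat$ kills $u$, a contradiction. \hfill$\square$

\smallskip
{\sc Proof of Theorem \ref{th:even}.} {\sc Step 1.} The function $\cD\Gamma_a|_C$ is killed by all $\partial(P|_\fra)$ of large degree,
so it is a polynomial. Hence it vanishes for $a<0$ and is a constant $\ell_C(f)$ for $a=0$. By Lemma \ref{l:exp} the limit exists and equals
$\ell_C(f)$, and $\ell=\ell_C$ is an invariant tempered distribution. Applying $\cD$ to (\ref{eq:germs}) with $a=0$, we get
$$
\sum_Ce_C\,\ell_C(f)=f(0).
$$
It remains to show that $\ell$ is a multiple of the delta-function.

\smallskip
{\sc Step 2.} Regard the terms of $\Gamma(f)|_C$ as rational functions and average them over $W$. By Lemma \ref{l:rat} we get a formal series
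$\ov\Gamma(f)$ of invariant polynomials. Since $\cD$ commutes with $W$ and $\cD1=1$, its constant term is $\ell(f)$.
Let $\mathcal B$ be the algebra of operators on $\frq$ generated by all $P$ and $\partial(P)$, $P\in\cI$. Then
$\ov\Gamma(Af)=A\ov\Gamma(f)$ for $A\in\mathcal B$. Therefore
\begin{equation}
\text{if $A\in\mathcal B$ and $(Ag)(0)=0$ for all $g$, then $\ell\circ A=0$.}
\label{eq:ann}
\end{equation}
This applies to $A=Q$. It also applies to
$$
[\partial(P_j),Q]-\partial(\square P_j)=2\sum_\nu y_\nu\,\partial\Bigl(\frac{\partial P_j}{\partial y_\nu}\Bigr),
$$
where $y_\nu$ are orthonormal coordinates on $\frq_\C$. Hence the Fourier transform $\hat\ell$ is killed by $\square$, by all
$\zeta_j$, and by $\frh$. These vector fields span the tangent spaces of $\frq'$, so $\hat\ell$ is locally constant there.

\smallskip
{\sc Step 3.} Consider $Y\in\frq$ at which the $dP_j$ are independent and the invariants take the same values as at a point
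$x\in\fra_\C$ lying on exactly one wall $\alpha=0$. Near $Y$ the distribution $\hat\ell$ depends only on $P_1,\dots,P_r$, and $D$ can be taken as one of
the local coordinates on $\R^r$. The $\zeta_j$ descend to fields on $\R^r$ tangent to the hypersurface $D=0$. Their determinant
$\det(\zeta_jP_l)$ is a nonzero multiple of $D$. So near our point they generate all fields tangent to this hypersurface. Hence
$\hat\ell=c_1+c_2\vartheta(D)$ near $Y$, where $\vartheta$ is the Heaviside function. Now
$$
\square\,\vartheta(D)=\Bigl(\square D-\frac{B(\mathrm{grad}\,D,\mathrm{grad}\,D)}{D}\Bigr)\,\vartheta'(D).
$$
The bracket belongs to $\cI$, so it can be evaluated at $x$. It equals $(2m_\alpha-2)B(\alpha,\alpha)\,(D/\alpha^2)(x)\ne0$. Thus $c_2=0$.

By the facts in Subsect.~\ref{ss:notation}, the remaining points with $D=0$ lie in an algebraic subset of codimension $\ge2$.
Such a set does not disconnect $\frq$. So $\hat\ell$ equals one and the same constant on all of $\frq'$.

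\smallskip
{\sc Step 4.} We can therefore choose $c_C$ so that $\ell'(f)=\ell(f)-c_Cf(0)$ has Fourier transform supported in $D=0$.
This transform has finite order, so $\ell'\circ\partial(D^m)=0$ for large $m$. The number $b=\partial(D^m)D^m$ is positive, since $D$ is real on
the Euclidean space $\frq^d$. The operator $A=\partial(D^m)\circ D^m-b$ satisfies the hypothesis of (\ref{eq:ann}). Hence
$0=\ell'\circ A=-b\,\ell'$. \hfill$\square$

\smallskip
{\sc Remark.} We do not evaluate the separate constants $c_C$. The formula $f(o)=\sum e_C\ell_C(f)$ of Step 1 does not need them.

\punct{Singular orbits.}
We return to arbitrary multiplicities. Let $x\in G/H$ be a semisimple point, that is, let the operator $s=s(x)$ of
Subsect.~\ref{ss:tangent} be semisimple. The fixed algebra $\frg^s$ is reductive and $\sigma$-stable. Write
$[\frg^s,\frg^s]=\frh_1\oplus\frq_1$. The identity component $H_x$ of the stabilizer of $x$ in $H$ has Lie algebra $\frh\cap\frg^s$.
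It acts on $\frq_1$ as the connected isotropy group of this symmetric pair. For small regular $X$ in a Cartan subspace of $\frq_1$, with
centralizer $M$ in $H_x$, put
$$
\Psi_f(X)=\int_{H/H_x}\int_{H_x/M}f(hh_1\exp X\cdot x)\,dh_1\,dh .
$$
This is an invariant integral of $f$ over the regular orbit of $\exp X\cdot x$.

\begin{corollary}
The right side of {\rm(\ref{eq:main})}, written for $\frq_1$ and applied to $\Psi_f$, equals $\int_{H/H_x}f(hx)\,dh$.
\end{corollary}

{\sc Proof.} This is Harish-Chandra's descent. If $h\exp X\cdot x\in\mathrm{supp}f$, then
$\Ad(h)\,se^{2\ad X}\Ad(h)^{-1}$ is bounded. Apply to this operator the holomorphic function that equals $z$ near each eigenvalue $z$ of $s$.
We see that $\Ad(h)\,s\Ad(h)^{-1}$ is bounded, uniformly in small $X$. The $H_\C$-orbit of a semisimple $s$ is closed \cite{Ric}, hence so
is its $H$-orbit. The group $H_x$ has finite index in the centralizer of $s$ in $H$. So $hH_x$ lies in a fixed compact set.
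Choose $\beta\in C_c^\infty(H)$ with $\int_{H_x}\beta(hh_1)\,dh_1=1$ on this set, and put
$$
f_1(Y)=\chi(Y)\int_H\beta(h)f(h\exp Y\cdot x)\,dh,\qquad Y\in\frq_1 .
$$
Here $\chi$ is an invariant cutoff as in Subsect.~\ref{ss:tangent}, and the argument given there shows that $f_1\in C_c^\infty(\frq_1)$.
We have $\Phi_{f_1}=\Psi_f$ near 0 and $f_1(0)=\int_{H/H_x}f(hx)\,dh$. Apply (\ref{eq:main}) to $f_1$. \hfill$\square$

\punct{Comparison of real forms.}
For small $x\in\fra_\C'$ define the {\it stable orbital integral}
$$
\Phi_f^{\rm st}(x)=\sum_j\frac1{\#W_j}\sum_{w\in W:\ wx\in\frc_j}\Phi_f^{\frc_j}(wx).
$$
It is the sum of orbital integrals over all $H$-orbits in $\frq$ having the same invariants as $x$.
Let $G^*/H^*$ be another symmetric space with the same complexified pair $(\frg_\C,\frh_\C)$. The Riemannian duals are isomorphic,
so we can identify the spaces $\fra$, the roots, and the multiplicities.

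\begin{corollary}
If $f\in C_c^\infty(G/H)$ and $f^*\in C_c^\infty(G^*/H^*)$ have equal stable orbital integrals near $0$, then
$$
i^{\,n_-}f(o)=i^{\,n_-^*}f^*(o^*).
$$
\end{corollary}

For inner forms of a group this is the familiar identity with the Kottwitz sign \cite{Kot}.

\smallskip
{\sc Proof.} Let $\mathcal C$ be the finite family of all $W$-translates in $\fra_\C$ of the Cartan subspaces of both spaces.
For $\frc\in\mathcal C$, the operator $\nabla_\frc$ and the function $\varepsilon_\frc^\circ=i^{n_-}\varepsilon_\frc$ do not depend on the real form,
by (\ref{eq:eps}) and (\ref{eq:ode}). Both are $W$-equivariant. Choose $Z$ so that each $Z^\frc$ lies in only one member of $\mathcal C$.
Collect the terms of (\ref{eq:main}) with $w^{-1}\frc_j=\frc$. We get
$$
i^{\,n_-}f(o)=\lim_{t\to+0}\sum_{\frc\in\mathcal C}\varepsilon_\frc^\circ(Z)\,\bigl(\nabla_\frc(\Phi_f^{\rm st}|_\frc)\bigr)(tZ).
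$$
The right side is the same for $f$ and $f^*$. \hfill$\square$

\end{document}
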